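\documentclass[12pt]{amsart}
\usepackage{amsmath, amsthm, amssymb}
\usepackage[margin=1.1in]{geometry}

\def\R{{\mathbb R}}
\def\E{{\mathbb E}}
\def\cR{{\mathcal R}}
\def\cG{{\mathcal G}}
\def\cA{{\mathcal A}}
\def\cK{{\mathcal K}}
\def\cM{{\mathcal M}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem*{definition}{Definition}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[The rate of vanishing viscosity for bounded vorticity]
{Sharp rates for vanishing viscosity in the plane with bounded vorticity}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass{Primary 76D05, 35Q31}
\keywords{Fluid mechanics, Inviscid limit, Rate of convergence}

\begin{abstract}
For bounded initial velocity and vorticity in the plane, the solutions of the Navier-Stokes and Euler equations differ on $[0,T]$ by at most a power of the viscosity $\nu$, with an exponent that decays exponentially in $T$. We show that for short time there is no such loss in the uniformly local $L^p$-norms, where the optimal rate $\sqrt{\nu t}$ holds. We also show that for large $T$ the exponential loss does occur, even when energy is finite and vorticity is integrable.
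\end{abstract}

\maketitle

\section{Introduction}\label{intro}
\noindent An incompressible fluid in the plane with viscosity $\nu>0$ obeys the Navier-Stokes equations
\begin{equation*}
(NS)\qquad \partial_t v_\nu+v_\nu\cdot\nabla v_\nu-\nu\Delta v_\nu=-\nabla p_\nu,\qquad \operatorname{div}v_\nu=0,\qquad v_\nu|_{t=0}=v^0,
\end{equation*}
and an ideal fluid with the same initial velocity obeys the Euler equations
\begin{equation*}
(E)\qquad \partial_t v+v\cdot\nabla v=-\nabla p,\qquad \operatorname{div}v=0,\qquad v|_{t=0}=v^0.
\end{equation*}
We write $\omega_\nu$, $\omega$, and $\omega^0$ for the vorticities. Our subject is the speed at which $v_\nu$ approaches $v$ when $\omega^0$ is bounded and has no further regularity.

When $\omega^0$ also decays, $(E)$ has a unique solution by the theorem of Yudovich \cite{Y}, and Chemin proves in \cite{Chemin} that the $L^2$-norm of $v_\nu-v$ on $[0,T]$ is of order at most $(\sqrt\nu)^{e^{-CT}}$. Seis gains a logarithmic factor in \cite{Seis}, and he records there the expectation that the true order is $\sqrt\nu$. Without decay, we rely on the following theorem. It is due to Serfati \cite{Serfati} for $(E)$ (see also \cite{TTY}), and to Giga, Matsui, and Sawada \cite{GMS} and Sawada and Taniuchi \cite{ST} for $(NS)$. Here $\mathbb P$ is the Leray projector.

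\begin{theorem}\label{exist}
Let $v^0$ be divergence-free, with $v^0,\omega^0\in L^\infty(\R^2)$. For each $\nu\ge0$, the equation $\partial_tv_\nu+\mathbb P\operatorname{div}(v_\nu\otimes v_\nu)=\nu\Delta v_\nu$ has a unique global solution with initial value $v^0$ whose velocity and vorticity are bounded on bounded time intervals. With an absolute constant $C$,
\begin{equation*}
\|\omega_\nu(t)\|_{L^\infty}\le\|\omega^0\|_{L^\infty},\qquad \|v_\nu(t)\|_{L^\infty}\le C\|v^0\|_{L^\infty}e^{Ct\|\omega^0\|_{L^\infty}}.
\end{equation*}
\end{theorem}

For these solutions Cozzi establishes uniform convergence for short time in \cite{C1}. In \cite{C2}, which is our starting point, she assumes $v^0\in L^2(\R^2)$ and $\omega^0\in L^\infty(\R^2)$, so that $v^0$ is bounded, and she proves for all $T>0$ and $\alpha\in(0,1)$ that
\begin{equation}\label{cozzi}
\|v_\nu-v\|_{L^\infty([0,T]\times\R^2)}\le C(T+1)(\sqrt\nu)^{\alpha e^{-C_1T}},
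\end{equation}
where $C$ and $C_1$ depend on the data. She obtains convergence for all $T$ without finite energy in \cite{C3}. More recently, Tai and Zheng \cite{TZ} treat convergence of the vorticity in this setting, and Radke \cite{R} treats mildly unbounded vorticity.

These works leave open whether the decay of the exponent in \eqref{cozzi} and in Chemin's estimate belongs to the equations or to the proofs. Bahouri and Chemin show in \cite{BC} that the H\"older exponent of the flow map can decay exponentially, but this concerns two particles of a single solution. He, Huang, and Yang \cite{HHY} construct a smooth steady state from which $v_\nu$ departs in time of order $\log(1/\nu)$, but for smooth data the error on a fixed time interval is $O(\nu)$.

We answer this question in Theorem \ref{main}. We first note that a bound like \eqref{cozzi} holds without finite energy, with $\alpha=1$, and with $C_1$ an absolute multiple of $\|\omega^0\|_{L^\infty}$. This part adapts a standard Lagrangian argument (see \cite{MP,DL}). We then prove two results which, to our knowledge, are new even for decaying vorticity. For $t\le c_0/(p\|\omega^0\|_{L^\infty})$, the error in the uniformly local $L^p$-norm is $O(\sqrt{\nu t})$, with no loss. For large $T$, on the other hand, there are data in the classes of both \cite{Chemin} and \cite{C2} for which the error on a unit disc is as large as $\nu^{e^{-cT}}$, even in the $L^1$-norm. Thus the best exponent on $[0,T]$ lies between two decaying exponentials, and the expected rate $\sqrt\nu$ fails for large time.

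For the short time result we compare stochastic and deterministic trajectories, as in \cite{CCS}, using the maximal function inequality as Crippa and De Lellis do in \cite{CDL}. Exponential integrability of $\nabla v$, which is also the basis of the losing estimates in \cite{CDE,BN}, allows us to give up integrability as time passes and to keep the power of $\nu$.

For the lower bound we build a chain of amplifiers at widely separated scales around the origin. A bounded odd vorticity subjects each amplifier to a logarithmically large strain whose sign alternates in time. The strain switches two rows of weak vortices on and off, and these stir a nearly passive patch by alternating sine shears, the mixing flow of Pierrehumbert \cite{P}. The stirring magnifies any discrepancy between the two fluids and converts it into a discrepancy of the moment $\int x_1x_2\,\omega$, whose far field drives the next amplifier. Each link takes a fixed time and raises the error to a fixed power $\lambda<1$. Our control of the strain rests on a version of the key lemma of Kiselev and \v Sver\'ak \cite{KS}. Related reduced models in logarithmic variables appear in \cite{EJ,KT}.

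Section \ref{defs} contains definitions and kernel estimates, and Section \ref{props} relates velocities to trajectories. In Section \ref{mainsec} we state the main theorem and prove it up to one lemma. Sections \ref{construct} and \ref{keyproof} contain the proof of that lemma.

\section{Some Definitions and Auxiliary Lemmas}\label{defs}
We set $\|f\|_{L^p_{ul}}=\sup_x\|f\|_{L^p(B(x,1))}$ and $\mu(r)=r\log(e+1/r)$. The function $\mu$ is increasing and concave. If $\cM$ denotes the maximal operator, then every continuous $f\in W^{1,1}_{loc}(\R^2)$ satisfies
\begin{equation}\label{max}
|f(x)-f(x')|\le C|x-x'|\big(\cM\nabla f(x)+\cM\nabla f(x')\big),
\end{equation}
and only radii up to $2|x-x'|$ are needed in $\cM$ (see \cite{CDL}). The next lemma is classical (see \cite{MP}).

\begin{lemma}\label{kernel}
Let $\cK$ be supported in $B(0,4)$, with $|\cK(x)|\le C|x|^{-1}$ and $|\nabla\cK(x)|\le C|x|^{-2}$. Let $X$ and $X'$ preserve area. If $|X-X'|\le r$ on the support of $f$ and $|x-x'|\le r$, then
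\begin{equation*}
\int|\cK(x-X(y))-\cK(x'-X'(y))|\,|f(y)|\,dy\le C\|f\|_{L^\infty}\mu(r).
\end{equation*}
\end{lemma}
\begin{proof}
Where $|x-X(y)|\le4r$, integrate the two kernels separately. Elsewhere their difference is at most $Cr|x-X(y)|^{-2}$, and it vanishes unless $|x-X(y)|\le8$.
\end{proof}

The lower bound uses vorticities which are odd in both variables. We identify them with their restrictions to $\Pi=(0,\infty)^2$. The velocity of such an $f$ is $u[f]=\nabla^\perp\int_\Pi G(\cdot,x')f(x')\,dx'$, where $\nabla^\perp=(-\partial_2,\partial_1)$ and, in complex notation,
\begin{equation}\label{green}
G(x,x')=\frac1{2\pi}\log\left|\frac{x^2-x'^2}{x^2-\overline{x'}^2}\right|
=-\frac1{4\pi}\log\left(1+\frac{16x_1x_2x_1'x_2'}{|x-x'|^2|x+x'|^2}\right).
\end{equation}

\begin{definition}
Let $D_i=x_i\partial_i$ and $[f]_k=\max_{|\alpha|\le k}\|D^\alpha f\|_{L^\infty}$, and put
\begin{equation*}
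U[f]=\Big(\frac{u_1[f]}{x_1},\frac{u_2[f]}{x_2}\Big),\qquad
\Lambda_f(r)=\frac4\pi\int_{\Pi\cap\{|x|>r\}}\frac{x_1x_2}{|x|^4}f(x)\,dx.
\end{equation*}
\end{definition}
\noindent Thus $U$ is the velocity in the coordinates $\log x_i$, and $u\cdot\nabla=U\cdot D$.

\begin{lemma}\label{quadrant}
Let $L\ge1$, $\cR=[e^{-32L},1]^2$, and $f\in L^1(\Pi)\cap L^\infty(\Pi)$.

{\rm(i)} If $|x'|\le|x|/2$, then
\begin{equation*}
G(x,x')=G(x',x)=-\frac4\pi\,\frac{x_1x_2x_1'x_2'}{|x|^4}\Big(1+O\Big(\frac{|x'|^2}{|x|^2}\Big)\Big),
\end{equation*}
and the $D$-derivatives of the error in either variable obey the same bound.

{\rm(ii)} On $\cR$ we have $|U[f]|\le CL\|f\|_{L^\infty}+C\|f\|_{L^1}$.

{\rm(iii)} If $f$ is supported in $\cR$, then $\int_\cR x_1x_2|U[f]|\le CL\int_\Pi x_1x_2|f|$.

{\rm(iv)} On $\cR$ we have
\begin{gather*}
|U[f](x)-\Lambda_f(|x|)(1,-1)|\le C[f]_1,\qquad |DU[f]|\le C[f]_2,\\
|D^2U[f]|\le C[f]_2+CL\|D^2f\|_{L^\infty}.
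\end{gather*}
\end{lemma}
\begin{proof}
Part (i) follows by expanding \eqref{green}. Part (ii) is the log-Lipschitz estimate for $u[f]$, combined with the vanishing of $u_i$ on $\{x_i=0\}$. For (iii), we differentiate \eqref{green} and substitute $\zeta=x^2$ to get, for $x'\in\cR$,
\begin{equation*}
\int_\cR|x|\,|\nabla_xG(x,x')|\,dx\le Cx_1'x_2'\int_{|\zeta|\le2}\frac{d\zeta}{|\zeta-x'^2|\,|\zeta-\overline{x'}^2|}\le CLx_1'x_2'.
\end{equation*}

For (iv), by symmetry and scaling we may work at a point with $x_2=1$ and $e^{-32L}\le x_1\le1$. Let $\chi$ be a cutoff, even in both variables, which equals $1$ near $[-1,1]\times\{1\}$ and is supported in $\{|x_2|\ge1/2,\ |x|\le2\}$. Near this segment the field $u[(1-\chi)f]-\Lambda_f(1)(x_1,-x_2)$ is harmonic, and by (i) it is $O([f]_0)$. Its first component is odd in $x_1$, so it contributes $O([f]_0)$ to each of the three estimates.

To treat $\chi f$, write $D_1=\mathcal D-D_2$, where $\mathcal D=x\cdot\nabla$ commutes with $U$. Then $D^\alpha U[\chi f]$ is a bounded combination of the quantities $x_1^{-1}\partial_2\Delta^{-1}h$ and $\partial_1\Delta^{-1}h$, with $h=\partial_2^k\mathcal D^l(\chi f)$ and $k+l\le|\alpha|$. Each such $h$ is a sum of terms $\tilde\chi D^\beta f$, with $|\beta|\le|\alpha|$, which are odd in $x_1$ and supported in the support of $\chi$. For such a term $h$ we have $|\partial_1\Delta^{-1}h|\le C\|h\|_{L^\infty}$ and
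\begin{equation*}
|x_1^{-1}\partial_2\Delta^{-1}h|\le C\min\big(\|\partial_2h\|_{L^\infty},\,L\|h\|_{L^\infty}\big),
\end{equation*}
by the mean value theorem and the log-Lipschitz estimate, respectively. We use the first bound when $|\beta|\le1$ and the second when $|\beta|=2$.
\end{proof}

\section{Properties of Solutions with Bounded Vorticity}\label{props}
From now on a bar denotes the difference of a viscous and an inviscid quantity, so that $\bar v=v_\nu-v$. Let $X_t$ be the flow of $v$. Given a planar Brownian motion $B_t$, let
\begin{equation*}
X^\nu_t(x)=x+\int_0^tv_\nu(s,X_s^\nu(x))\,ds+\sqrt{2\nu}\,B_t.
\end{equation*}
Since $v_\nu$ is log-Lipschitz, $X_t^\nu$ is an area-preserving homeomorphism for every path. By the Feynman-Kac formula, bounded solutions of $\partial_tf+v_\nu\cdot\nabla f=\nu\Delta f$, among them $\omega_\nu$, satisfy
\begin{equation}\label{FK}
f(t)=\E\big[f(0)\circ(X_t^\nu)^{-1}\big].
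\end{equation}

In the rest of this section we assume that
\begin{equation}\label{normal}
|v|,\ |v_\nu|,\ |\omega|,\ |\omega_\nu|\le1\quad\text{on }[0,T]\times\R^2.
\end{equation}
Let $S$ be convolution with a radial mollifier supported in $B(0,1)$. For divergence-free $u$ we have $(Id-S)u=\cK*\operatorname{curl}u$, where $\cK$ is the kernel of $(Id-S)\nabla^\perp\Delta^{-1}$. By Newton's theorem $\cK$ is supported in the closed unit disc, and Lemma \ref{kernel} applies to it. In particular, $|v(x)-v(x')|\le C\mu(|x-x'|)$.

For a random function $F$ we write $\|F\|_r=\sup_{x_0}(\E\int_{B(x_0,1)}|F|^r)^{1/r}$. When $t\le1$, both flows map each unit disc into a disc of radius $2$, so for deterministic $f$,
\begin{equation}\label{compose}
\|f\circ X_t\|_r+\|f\circ X_t^\nu\|_r\le C\|f\|_{L^r_{ul}}.
\end{equation}

\begin{lemma}\label{velocity}
Under \eqref{normal} we have
\begin{align}
\|S\bar v(t)\|_{L^\infty}&\le C\nu t+C\int_0^t\|\bar v(s)\|_{L^1_{ul}}\,ds,\label{low}\\
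\|(Id-S)\bar v(t)\|_{L^\infty}&\le C\mu\big(\E\|X_t^\nu-X_t\|_{L^\infty}\big),\label{highinf}\\
\|(Id-S)\bar v(t)\|_{L^r_{ul}}&\le C_r\big(\|X^\nu_t-X_t\|_r+\nu t\big)\qquad(t\le1),\label{highr}
\end{align}
where $C_r$ is locally bounded in $r\in[2,\infty)$.
\end{lemma}
\begin{proof}
The kernel of $S\mathbb P\operatorname{div}$ is $O((1+|x|)^{-3})$, which gives \eqref{low}. Estimate \eqref{highinf} follows from \eqref{FK}, Lemma \ref{kernel}, and Jensen's inequality.

For \eqref{highr}, take a smooth field $\phi$ supported in $B(x_0,1)$ with $\|\phi\|_{L^{r'}}=1$, and let $\Phi(y)=\int\cK(x-y)\cdot\phi(x)\,dx$. Then $\Phi$ is supported in $B(x_0,2)$, we have $\|\Phi\|_{L^1}+\|\cM\nabla\Phi\|_{L^{r'}}\le C_r$, and
\begin{equation*}
\Big|\int\phi\cdot(Id-S)\bar v\Big|\le\E\int|\Phi\circ X_t^\nu-\Phi\circ X_t|.
\end{equation*}
The event $\sqrt{2\nu}|B_t|>1$ has probability at most $4\nu t$ and contributes at most $C_r\nu t$. Off this event the integrand is supported in $B(x_0,4)$, and we apply \eqref{max} and H\"older's inequality.
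\end{proof}

\begin{lemma}\label{expint}
Under \eqref{normal} there exist a function $g\ge0$ and an absolute constant $c_1\in(0,1)$ such that
\begin{equation*}
|v(t,x)-v(t,x')|\le(g(t,x)+g(t,x'))|x-x'|,\qquad\|e^{2c_1g(t)}\|_{L^1_{ul}}\le C.
\end{equation*}
\end{lemma}
\begin{proof}
By \eqref{max} we can take $g=C(1+\cM\nabla v)$, with radii at most $2$ in $\cM$. Since $v=Sv+\cK*\omega$, the Calder\'on-Zygmund inequality gives $\|g\|_{L^r_{ul}}\le Cr$ for $r\ge2$. Now sum the exponential series.
\end{proof}

\section{Statement and Proof of the Main Theorem}\label{mainsec}
\begin{theorem}\label{main}
There are absolute positive constants $C_0$, $c_0$, and $T_*$ for which the solutions in Theorem \ref{exist} have the following properties.

{\rm(a)} If $\|v^0\|_{L^\infty}\le V$ and $\|\omega^0\|_{L^\infty}\le M$, then for all $T>0$ and $\nu>0$,
\begin{equation*}
\|v_\nu-v\|_{L^\infty([0,T]\times\R^2)}\le C(V,M,T)\,(\sqrt\nu)^{e^{-C_0MT}}.
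\end{equation*}

{\rm(b)} Under the same assumptions, if $2\le p<\infty$ and $0\le t\le c_0/(pM)$, then
\begin{equation*}
\|(v_\nu-v)(t)\|_{L^p_{ul}}\le C(V,M,p)\sqrt{\nu t}.
\end{equation*}

{\rm(c)} For every $T\ge T_*$ and every sufficiently small $\nu$, there exists $v^0\in L^2(\R^2)$ with $\omega^0\in C_c^\infty(B(0,1))$ and $\|\omega^0\|_{L^\infty}\le1$ such that
\begin{equation*}
\|(v_\nu-v)(T)\|_{L^1(B(0,1))}\ge\nu^{e^{-T/T_*}}.
\end{equation*}

{\rm(d)} Let $\mathcal X$ be the set of divergence-free $v^0\in L^2(\R^2)$ with $\|\omega^0\|_{L^1}\le1$ and $\|\omega^0\|_{L^\infty}\le1$, with the $L^2$-metric. For every $v^0$ in a dense $G_\delta$ subset of $\mathcal X$ and every rational $T\ge T_*$,
\begin{equation*}
\limsup_{\nu\to0}\ \nu^{-e^{-T/T_*}}\|(v_\nu-v)(T)\|_{L^1_{ul}}\ge\tfrac12.
\end{equation*}
\end{theorem}

\begin{remark}
The shear flows $v^0=(0,k^{-1}\sin kx_1)$ with $k=(\nu t)^{-1/2}$ show that the rate in (b) is optimal. The lower bounds in (c) and (d) carry over to every $L^p$-norm, $1\le p\le\infty$. Hence (a) and Chemin's estimate are optimal for large $T$, apart from the constant multiplying $T$. We do not determine the best value of that constant.
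\end{remark}

\begin{proof}
For (a) and (b) we rescale time by $M$, and length by means of the velocity bound in Theorem \ref{exist}, so that \eqref{normal} holds.

(a) Since $|\bar v|\le2$, we may assume that $\nu$ is small. Let $y(t)=\E\|X_t^\nu-X_t\|_{L^\infty}+\|S\bar v(t)\|_{L^\infty}$. By \eqref{highinf}, $\|\bar v\|_{L^\infty}\le C\mu(y)$. The equations for the flows and \eqref{low} then give
\begin{equation*}
y(t)\le C\sqrt{\nu T}+C\int_0^t\mu(y(s))\,ds
\end{equation*}
with $C$ absolute. Osgood's Lemma yields $y\le C_T(\sqrt\nu)^{e^{-CT}}$ on $[0,T]$. Because $\mu(y)\le C_Ty^{e^{-T}}$ for $y\le1$, we obtain (a) with $C_0=C+1$.

(b) We may assume that $\nu t\le1$. Let $c_0=c_1/2$, and define $r(t)$ by $1/r(t)=1/(2p)+t/c_1$, so that $p\le r(t)\le2p$ for $t\le c_0/p$. Put $\eta=X^\nu-X-\sqrt{2\nu}B$ and $\tilde g=g\circ X+g\circ X^\nu$. Lemma \ref{expint} and Gronwall's Lemma give
\begin{equation*}
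|\eta(t)|\le\int_0^te^{\int_s^t\tilde g}\Big(\sqrt{2\nu}\,|B_s|\,\tilde g(s)+|\bar v(s,X_s^\nu)|\Big)ds.
\end{equation*}
By Jensen's inequality in time, \eqref{compose}, and Lemma \ref{expint}, we have $\|e^{\int_s^t\tilde g}\|_{c_1/(t-s)}\le C$. Since $1/r(t)=1/r(s)+(t-s)/c_1$, H\"older's inequality implies
\begin{equation*}
\|\eta(t)\|_{r(t)}\le C_p\int_0^t\Big(\sqrt{\nu s}+\|\bar v(s)\|_{L_{ul}^{r(s)}}\Big)ds.
\end{equation*}
By \eqref{low} and \eqref{highr}, the function $y(t)=\|\bar v(t)\|_{L^{r(t)}_{ul}}$ therefore satisfies the linear inequality $y(t)\le C_p\sqrt{\nu t}+C_p\int_0^ty$. This proves (b).

(c) We use the following lemma, which is proved in Sections \ref{construct} and \ref{keyproof}.

\begin{lemma}\label{key}
There are absolute constants $T_0$, $M_0$, and $\lambda\in(0,10^{-3})$ with the following property. For each integer $J\ge1$ and all sufficiently small $\nu$, there is a smooth $\omega^0$, odd in both variables and bounded by $M_0$, such that
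\begin{equation*}
\|\bar v(JT_0)\|_{L^1(B(0,1))}\ge\nu^{\lambda^J}.
\end{equation*}
The support of $\omega^0$ shrinks to the origin as $\nu\to0$.
\end{lemma}

Let $T_*=M_0T_0$, $J=\lfloor T/T_*\rfloor$, and $a=JT_0/T\le1/M_0$. We apply the lemma with viscosity $\nu/a$ and pass to $av_{\nu/a}(at,x)$ and $av(at,x)$. These solve $(NS)$ and $(E)$ with vorticity bounded by $1$. At time $T$ they differ in $L^1(B(0,1))$ by at least $a(\nu/a)^{\lambda^J}$. Since $\lambda^J<e^{-J-1}<e^{-T/T_*}$, the estimate in (c) follows. As $\omega^0$ has mean zero and shrinking support, $\|v^0\|_{L^2}$ and $\|\omega^0\|_{L^1}$ are finite and tend to $0$ with $\nu$.

(d) The space $\mathcal X$ is complete. Let $\mathcal U_{T,k}$ consist of those data for which $\|\bar v(T)\|_{L^1_{ul}}>\frac12\nu^{e^{-T/T_*}}$ for some $\nu<1/k$. Both solution maps are continuous from $\mathcal X$ to $L^2$ by Yudovich's energy estimate, so $\mathcal U_{T,k}$ is open.

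By cutting off the stream function and multiplying by a constant slightly less than $1$, we can approximate any element of $\mathcal X$ by a compactly supported field $u^0$ whose vorticity has both norms less than $1$. Take $v^0$ from (c) with $\nu$ small. For large $|x_0|$, the field $v^0+u^0(\cdot+x_0)$ lies in $\mathcal X$, and it tends weakly to $v^0$ as $|x_0|\to\infty$. By compactness and uniqueness, the corresponding solutions of $(NS)$ and $(E)$ tend locally uniformly to those with data $v^0$. Hence $u^0+v^0(\cdot-x_0)\in\mathcal U_{T,k}$ for large $|x_0|$. Thus $\mathcal U_{T,k}$ is dense, and Baire's theorem completes the proof.
\end{proof}

\section{Construction of the Data for Lemma \ref{key}}\label{construct}
We first fix the parameters. Let $n=10^8$, $T_0=n+\frac12$, $T=JT_0$, and $\lambda=12895.5/(n+12099.75)$. For large $L$ and $j\ge1$ put
\begin{gather*}
\ell_j=\lambda^{j-1},\qquad L_j=\ell_jL,\qquad K_j=e^{L_j},\qquad N_j=K_j^{1/100},\\
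\delta_j=N_j^{1/4-n},\qquad S_j=K_j^{-129}N_j^{9/2},\qquad t_j=(j-1)T_0.
\end{gather*}
The numbers $\delta_j$ and $S_j$ will measure the input and output of the $j$th amplifier. We chose $\lambda$ so that the first identity below holds, and we define $\nu$ and $S_0$ by the second:
\begin{equation}\label{match}
K_j^{121}S_{j-1}=\delta_j\quad(j\ge2),\qquad S_0=\sqrt\nu=\delta_1K_1^{-32}N_1^{-1/2}.
\end{equation}
Every small $\nu$ arises from some large $L$, and $\nu\le K_1^{-2\cdot10^6}\le K_1^{-129/\lambda}$.

Constants $c$ and $C$ may now depend on $J$, but not on $L$. We write $A\lesssim A'$ if $A\le L^CA'$, and $A\approx A'$ if $A\lesssim A'\lesssim A$. We call a term \emph{negligible} if it is $O(\nu^{3/4})$. Such a term stays far below $S_0$ after multiplication by $K_1^{1000}$, and we drop it from estimates whose right side contains $S_0$.

Fix a smooth function $\theta$ with $|\theta|\le1.01$, constant for $t\le-1$ and for $t\ge n+1$, which has these properties.
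\begin{enumerate}
\item[($\theta1$)] On $(-\infty,\frac12]$ we have $\theta\ge\frac1{800}$, with equality only at $0$, and $\theta''(0)>0$. On $(-\infty,\frac18]\cup[\frac12,1]$ we have $\theta\le\frac12$.
\item[($\theta2$)] For $1\le k\le n$, the function $(-1)^{k-1}\theta$ is nonnegative on $[k-1,k]$ and attains the value $1.01$ there.
\item[($\theta3$)] $\theta$ is nondecreasing on $[n,\infty)$, $\theta(n)=0$, and $\theta(t)=1+t-T_0$ near $T_0$.
\end{enumerate}
Let $\theta_j(t)=\theta(t-t_j)$ for $j\le J$, and let $\theta_{J+1}=0$.

Our first task is to produce the strain $L_j\theta_j'$ at the scale of the $j$th amplifier. Take smooth $\chi_1,\chi_2$ with values in $[0,1]$, where $\chi_1$ is supported in $[1,4]$ and equals $1$ on $[2,3]$, while $\chi_2=0$ on $(-\infty,2]$ and $\chi_2=1$ on $[3,\infty)$. Define
\begin{equation*}
\Omega(t,s)=\sum_{j=1}^J\Big((1+\|\theta'\|_{L^\infty})\,\ell_j\chi_1(s/\ell_j)+(\ell_j\theta_j'-\ell_{j+1}\theta_{j+1}')\chi_2(s/\ell_j)\Big).
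\end{equation*}
Then $\Omega=\ell_j\theta_j'$ for $4\ell_j\le s\le\ell_{j-1}$ (with $\ell_0=\infty$), $\Omega=0$ for $s\le\ell_J$, and $\Omega\ge\ell_j$ for $2\ell_j\le s\le3\ell_j$. In the variables $a_i=-L^{-1}\log x_i$, we call
\begin{equation}\label{model}
\dot a=\Omega(t,\min a)(-1,1),\qquad\min a=\min(a_1,a_2),
\end{equation}
the \emph{model flow}. It preserves $s=(a_1+a_2)/2$.

\begin{lemma}\label{modelsol}
There is a Lipschitz function $F(t,a)$ on $[0,T]\times\R^2$, transported by \eqref{model} and bounded independently of $J$, such that $F(t,s,s)=\frac\pi2\partial_s\Omega(t,s)$. It is supported in the union of the sets $\{\ell_j\le s\le4\ell_j,\ \min a\ge\ell_j/4\}$, $j\le J$.
\end{lemma}
\begin{proof}
We work in the band $\ell_j\le s\le4\ell_j$. While $\min a\in[4\ell_{j+1},\ell_j]$, we have $\dot a_i=\pm\ell_{j+1}\theta'_{j+1}$, so during any stay in this range $\min a$ varies by at most $3\lambda\ell_j$.

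The $\chi_1$-part of $\frac\pi2\partial_s\Omega$ depends only on $s$, so it is transported. We multiply it by the transported cutoff which at time $0$ is a Lipschitz function of $\min a$, equal to $0$ below $\ell_j/2$ and to $1$ above $3\ell_j/4$. This cutoff always equals $1$ on the diagonal and $0$ where $\min a\le\ell_j/4$.

The $\chi_2$-part is a smooth function $h(t,s)$, compactly supported in $\R\times[2\ell_j,3\ell_j]$. For these $s$, a trajectory meets the diagonal at most once, and with speed at least $\ell_j$. We assign it the value $h(t_*,s)$ if it meets the diagonal at a time $t_*\in\R$, and the value $0$ otherwise. By transversality the result is Lipschitz, and it vanishes where $\min a\le\ell_j/4$. Let $F$ be the sum of the two parts.
\end{proof}

We set $\Theta^{app}(t,x)=F(t,a)$, and we let $\Theta(T)$ be the mollification of $\Theta^{app}(T)$ at unit scale in the variables $\log x_i$.

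Next we define the amplifiers $m_j$ for $j\le J$. When discussing one of them we omit the index $j$. Given a real number $\tau$, we introduce coordinates $y$, $z$, and $p$ by
\begin{equation*}
x=K^{-30}(e^\tau y_1,e^{-\tau}y_2),\qquad z=K(y_1-1,y_2-1),\qquad p=(K(y_1-1),y_2/K).
\end{equation*}
We measure $z$ in the maximum norm. Let
\begin{equation*}
\Sigma_0=\{|z|\le5N^2\},\qquad\Sigma_1=\{|p_1|\le3N^5,\ \tfrac12\le p_2\le3\},
\end{equation*}
and let $\Sigma_2$ be the mirror image of $\Sigma_1$ under $y_1\leftrightarrow y_2$. The \emph{natural coordinates} are $z$ on $\Sigma_0$, $p$ on $\Sigma_1$, and the mirror image of $p$ on $\Sigma_2$. Fix nonnegative $\rho\in C_c^\infty(-2,2)$ and $\varphi\in C_c^\infty(1,2)$, with $\rho=1$ on $[-1,1]$ and $\int\varphi=1$. Using $\tau=L_j\theta_j(T)$, define $m(T)=\sigma^1(T)+\sigma^2(T)+W(T)$ by
\begin{gather*}
\sigma^1(T)=\frac NK\rho(p_1/N^5)\varphi(p_2)\cos p_1,\qquad\sigma^2(T,y_1,y_2)=-\sigma^1(T,y_2,y_1),\\
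W(T)=K^{-5}\chi(z)\cos z_1,\qquad\chi(z)=\rho(z_1/N^2)\rho(z_2/N^2).
\end{gather*}
We write $\sigma=\sigma^1+\sigma^2$. With respect to $dy$, we have $\|\sigma\|_{L^1}\le CN^6/K$ and $\|W\|_{L^1}\le C\Gamma$, where $\Gamma=K^{-7}N^4$.

Let $\omega$ be the smooth odd solution of $(E)$ with \emph{final} value $\omega(T)=\Theta(T)+\sum_jm_j(T)$. The datum for Lemma \ref{key} is $\omega^0=\omega(0)$. It is bounded by an absolute constant $M_0$. We transport each of the pieces $\Theta$, $m_j$, $\sigma^i$, $W$ by $v$. A subscript $\nu$ denotes the solution of $\partial_tf+v_\nu\cdot\nabla f=\nu\Delta f$ which agrees with the given piece at time $0$. At time $t$, the coordinates of the $j$th amplifier are defined with $\tau=\tau_j(t)$, where
\begin{equation*}
\tau_j'(t)=\Lambda_{\omega(t)}(K_j^{-6}),\qquad\tau_j(T)=L_j\theta_j(T).
\end{equation*}
Finally, we introduce the widely separated annuli
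\begin{equation*}
\cG_j=\{K_j^{-5}\le|x|\le K_j^{-1/5}\},\qquad\cA_j=\{K_j^{-31}\le|x|\le K_j^{-27}\}.
\end{equation*}
From the origin outward, their order is $\cA_1,\cG_1,\cA_2,\cG_2,\dots$. We call a Brownian path \emph{good} if $\sup_{t\le T}|B_t|\le L$. The other paths have probability at most $Ce^{-cL^2}$.

\begin{lemma}\label{rough}
The following hold on $[0,T]$.

{\rm(i)} On $\cR$, both $U[\omega]$ and $U[\omega_\nu]$ equal $L\Omega(t,\min a)(1,-1)+O(1)$. Also, $\tau_j'=L_j\theta_j'+O(1)$ and $\tau_j=L_j\theta_j+O(1)$.

{\rm(ii)} $\|D\Theta\|_{L^\infty}+\|D^2\Theta\|_{L^\infty}\le C/L$.

{\rm(iii)} Under $X$, and under $X^\nu$ for good paths, the particles of $\Theta$ in $\Pi$ stay in $\cR\cap\bigcup_j\cG_j$. Those of $m_j$ stay in $\cR\cap\cA_j$, and their coordinates $y_1,y_2$ change only by bounded factors.
\end{lemma}
\begin{proof}
At the point with modulus $e^{-Ls}$ and argument $\phi$, we have $\Theta^{app}=F(t,s,s)+O((1+|\log\sin2\phi|)/L)$. Hence $\Lambda_{\Theta^{app}}(e^{-Ls})=L\Omega(t,s)+O(1)$, and Lemma \ref{quadrant}(iv) shows that $U[\Theta^{app}]$ has the form in (i). Since $|D\Theta^{app}|\le C/L$, Lemma \ref{quadrant}(ii) gives
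\begin{equation*}
|(\partial_t+v\cdot\nabla)(\omega-\Theta^{app})|\le C/L+C\|\omega-\Theta^{app}\|_{L^\infty}.
\end{equation*}
Integrating backward from $T$, we find $\|\omega-\Theta^{app}\|_{L^\infty}\le C/L$. This gives (i) for $\omega$ and $\tau_j$. In the variables $\log x_i$ the model field has bounded Lipschitz constant, so Euler trajectories stay within $O(1)$ of model trajectories. This gives (iii) for $X$.

The bound (ii) holds at time $T$. Suppose that its left side is at most $1$ on $[t,T]$. On the support of $\Theta$, parts (i) and (iv) of Lemma \ref{quadrant} give $|DU[\omega]|\le C$ and $|D^2U[\omega]|\le C+CL\|D^2\Theta\|_{L^\infty}$. Differentiating $\partial_t\Theta+U[\omega]\cdot D\Theta=0$ once yields $|D\Theta|\le C/L$. Differentiating twice then yields
\begin{equation*}
|(\partial_t+v\cdot\nabla)D^2\Theta|\le C\|D^2\Theta\|_{L^\infty}+C/L.
\end{equation*}
Gronwall's Lemma and continuity prove (ii). In particular, $\nu\Delta\Theta$ is negligible. Now
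\begin{equation}\label{thetaeq}
(\partial_t+v_\nu\cdot\nabla-\nu\Delta)(\omega_\nu-\Theta)=(\partial_t+v_\nu\cdot\nabla-\nu\Delta)\bar\Theta=-U[\bar\omega]\cdot D\Theta+\nu\Delta\Theta.
\end{equation}
The maximum principle, Lemma \ref{quadrant}(ii), and Gronwall's Lemma give $\|\omega_\nu-\Theta\|_{L^\infty}\le C/L$, and hence (i) for $\omega_\nu$. For good paths $\sqrt{2\nu}|B_t|\le\nu^{1/3}x_i$ on $\cR$, so we can compare $X^\nu-\sqrt{2\nu}B$ with the model flow as before.
\end{proof}

If we restrict the expectation in \eqref{FK} to good paths, each viscous piece changes by a function which is negligible in $L^\infty$ and in $L^1((1+|x|^2)dx)$. We therefore treat the viscous pieces as supported in the sets described in (iii).

By Lemma \ref{quadrant}(i) and the definition of $\tau$, on $\cA_j$ we have
\begin{equation}\label{ext}
U[\omega-m]=\tau'(1,-1)+R,\qquad|D^\alpha R|\le K^{-7}\quad(|\alpha|\le2).
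\end{equation}
Let $G_\tau(y,y')$ be the Green's function \eqref{green} in the coordinates $y$. It is given by the last expression in \eqref{green}, with $|x|^2$ replaced by $|y|_\tau^2=e^{2\tau}y_1^2+e^{-2\tau}y_2^2$. Put $\psi[f]=\int G_\tau(\cdot,y')f(y')\,dy'$. Euler particles in $\cA_j$ then move according to
\begin{equation*}
\dot y=\nabla_y^\perp\psi[m]+(y_1R_1,y_2R_2).
\end{equation*}
A stream function $\psi$ produces the velocities $\dot p=\nabla_p^\perp\psi$ and $\dot z=K^2\nabla_z^\perp\psi$. In what follows, $\partial_\tau\psi[f]$ means that only the kernel is differentiated. Define
\begin{equation*}
b(r)=r\int e^{-rs}\varphi(s)\,ds,\qquad b_1=b(K^2e^{-2\tau}),\qquad b_2=b(K^2e^{2\tau}),\qquad b_i'=\partial_\tau b_i.
\end{equation*}

\begin{lemma}\label{shear}
{\rm(i)} If $y$ and $y'$ lie in two different rectangles $\Sigma_i$, then the derivatives of order at most $3$ of $G_\tau$ and $\partial_\tau G_\tau$ in natural coordinates are $O(N^6/K)$.

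{\rm(ii)} If $f$ is supported in $\Sigma_1$ and $k\le2$, then $\|\nabla_p\psi[f]\|_{C^k(\Sigma_1)}\le CLN^5\|f\|_{C^k}$ in the coordinates $p$. The same holds on $\Sigma_2$.

{\rm(iii)} In natural coordinates, the Euler velocity on $\Sigma_1\cup\Sigma_2$ is $O(LN^6/K)$, and $\|\sigma^i(t)\|_{C^2}\le CN/K$. On $\Sigma_0$,
\begin{equation}\label{stream}
K^2\psi[\sigma]=N(b_2\cos z_2-b_1\cos z_1)+\Psi,
\end{equation}
where $|\nabla_z\Psi|+|\nabla_z^2\Psi|+|\nabla_z\partial_\tau\Psi|\le CN^{-4}$, and Euler particles satisfy
\begin{equation}\label{zeq}
\dot z=N(b_2\sin z_2,\ b_1\sin z_1)+O(N^{-4}).
\end{equation}
\end{lemma}
\begin{proof}
Let $\kappa=K^2e^{-2\tau}$. Then $cN^{-2}\le\kappa\le K^5$, and
\begin{equation*}
|y-y'|_\tau^2=\kappa^{-1}(p_1-p_1')^2+\kappa(p_2-p_2')^2.
\end{equation*}

(i) For $y\in\Sigma_0$ and $y'\in\Sigma_1$, we have $|y-y'|_\tau^2\ge cK^2e^{-2\tau}$ and $|y+y'|_\tau^2\ge e^{2\tau}$. The last fraction in \eqref{green} is therefore $O(1/K)$. Relative to the size of each of its factors, a derivative in $z_1$ or $p_1'$ costs at most $C(1+1/\kappa)\le CN^2$, and any other derivative costs at most $C$. For $y\in\Sigma_1$ and $y'\in\Sigma_2$, the fraction is $O(K^{-2})$ and each derivative costs at most $C$. The other cases follow by symmetry.

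(ii) We extend $f$ oddly and let the derivatives fall on it. The two components of the kernel are bounded by $C|h_2|/(\kappa^{-2}h_1^2+h_2^2)$ and $C|h_1|/(h_1^2+\kappa^2h_2^2)$, where $h=p-p'$. On $\Sigma_1$ and each of its three images, we integrate the former first in $h_2$ and the latter first in $h_1$. The results are at most $CLN^5$ and $CL$.

(iii) We first prove \eqref{stream} with $\sigma(t)$ replaced by $\sigma(T)$, regarded as a function of $y$. By symmetry it suffices to treat $\sigma^1$. The function $G_\tau$ is the Green's function of the half-plane $\{y_2>0\}$ minus its reflection in $\{y_1=0\}$. On $\Sigma_0\times\Sigma_1$ the reflected term equals
\begin{equation*}
-\frac1{4\pi}\log\Big(1+\frac{4K^{-1}y_2p_2'}{\kappa^{-2}K^2(y_1+y_1')^2+(p_2'-y_2/K)^2}\Big).
\end{equation*}
The relevant derivatives of this term are $O(K^{-2})$, so it contributes $O(N^6/K)$. Let $\zeta(p_1)=\rho(p_1/N^5)\cos p_1$. Solving $(\kappa\partial_{p_1}^2+\kappa^{-1}\partial_{p_2}^2)\psi=\sigma^1(T)$ in the half-plane by the Fourier transform, we find that the main term contributes
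\begin{gather*}
-\frac N{2\pi}\int\hat\zeta(k)\,\frac{H(\kappa|k|,z_2)}{|k|}\,e^{ikz_1}\,dk,\\
H(r,z_2)=K\sinh\Big(\frac rK\Big(1+\frac{z_2}K\Big)\Big)\int e^{-rs}\varphi(s)\,ds.
\end{gather*}
The difference $H-b(r)$ and its derivatives under $r\partial_r$ and $\partial_{z_2}$ are $O(N^2K^{-1}re^{-r/2})$. Since $(1+k^2)|\hat\zeta|\le CN^5$, replacing $H$ by $b$ costs $O(N^8/K)$. Next, uniformly in $\kappa$,
\begin{equation*}
\big|b(\kappa|k|)-|k|\,b(\kappa)\big|\le C\big||k|-1\big|,
\end{equation*}
and the same is true with $rb'(r)$ in place of $b(r)$. Moreover, $\int(1+|k|)\big||k|-1\big||\hat\zeta|\,dk\le CN^{-5}$. Once a derivative in $z_1$ has been taken, we can therefore replace $b(\kappa|k|)/|k|$ by $b(\kappa)$ at the cost $O(N^{-4})$. This leaves $-Nb_1\zeta(z_1)$, which equals $-Nb_1\cos z_1$ on $\Sigma_0$.

We now argue backward from $T$, for as long as the three pieces lie in their rectangles and $\|\sigma^i(t)\|_{C^2}\le2\|\sigma^i(T)\|_{C^2}$. By (i), (ii), and \eqref{ext}, the velocity on $\Sigma_1\cup\Sigma_2$ is $O(LN^6/K)$ in $C^2$. The flow there is thus $C^2$-close to the identity, and $\|\sigma(t)-\sigma(T)\|_{L^1}\le CLN^{12}K^{-2}$. By (i), this difference adds only $O(LN^{18}/K)$ to the derivatives of $\Psi$, so \eqref{stream} holds. The contributions of $W$ and $R$ to $\dot z$ are $O(LK^{-4})$, which gives \eqref{zeq}. In particular, the particles of $W$ move by $O(N)$ in $z$. The assumptions therefore persist on $[0,T]$.
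\end{proof}

We will use the following facts about $b_1$, and the corresponding facts about $b_2$. They follow from Lemma \ref{rough}(i), since $b>0$ and $b(r)+r|b'(r)|\le Cre^{-r/2}$. Both $b_1$ and $b_1'$ are bounded, and they are negligible when $\theta_j\le\frac12$. The integral of $b_1$ is at least $c/L$ over any time interval on which $\theta_j$ passes from $\frac12$ to $1.01$. Finally, let $\beta_j=b_1$ for $t\ge t_j+n$, and let $\beta_j=0$ at earlier times. Then
\begin{equation}\label{pulse}
\begin{gathered}
\beta_j(t)\ge c\quad\text{if }|t-t_{j+1}|\le1/L,\qquad\int_0^T\beta_j\,dt\le C/L,\\
\int_{t_j+n}^tb_1'\,ds=L_j^{-1}\big(\beta_j(t)+O(1/L)\big)\quad\text{if }t\ge t_j+n.
\end{gathered}
\end{equation}
Indeed, by ($\theta3$) we have $\tau'=L_j+O(1)$ on a fixed neighborhood of $t_{j+1}$, while $b_1+|b_1'|\le K^{-c}$ at all other times after $t_j+n$.

\section{Proof of Lemma \ref{key}}\label{keyproof}
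We measure the difference between the two solutions by the quantities
\begin{gather*}
g=\int_\Pi x_1x_2|\bar\Theta|\,dx,\qquad q_j=\int_\Pi x_1x_2\,\bar m_j\,dx,\qquad h_j=K_j^{-7}\sup_{[\phi]_1\le1}\Big|\int_\Pi x_1x_2\,\phi\,\bar m_j\,dx\Big|,\\
Q=S_0+g+\sum_{j=1}^J(|q_j|+h_j),\qquad Q^*(t)=\sup_{s\le t}Q(s).
\end{gather*}
Let $x$ lie in one of the annuli other than $\cA_i$. Lemma \ref{quadrant}(i) shows that, up to negligible terms,
\begin{equation}\label{far}
U[\bar m_i](x)=\frac{4q_i}{\pi|x|^6}\big(x_1^2-3x_2^2,\ 3x_1^2-x_2^2\big)+O(h_i|x|^{-4})
\end{equation}
if $x$ is farther from the origin than $\cA_i$. If $x$ is closer, then $|U[\bar m_i](x)|\le CK_i^{131}h_i\le h_i|x|^{-4}$. Likewise, $|U[\bar\Theta]|\le Cg|x|^{-4}$ on each $\cA_j$.

The next lemma shows that $g$ grows at a bounded rate, although the strain is of order $L$.

\begin{lemma}\label{gen}
We have $g(t)\le C\int_0^tQ(s)\,ds$.
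\end{lemma}
\begin{proof}
Multiply \eqref{thetaeq} by $x_1x_2\operatorname{sgn}\bar\Theta$ and integrate over $\Pi$. The diffusion term has a favorable sign, because the weight is harmonic. By Lemma \ref{rough}(i), $v_\nu\cdot\nabla(x_1x_2)=x_1x_2(U_1+U_2)[\omega_\nu]=O(x_1x_2)$ on $\cR$. Hence
\begin{equation*}
g'\le Cg+S_0+\frac CL\int_{\operatorname{supp}\Theta}x_1x_2|U[\bar\omega]|\,dx.
\end{equation*}
The integral is at most $CLQ$, by Lemma \ref{quadrant}(iii), the bounds above on $U[\bar m_i]$, and the estimate $\int_\cR x_1x_2|x|^{-4}dx\le CL$.
\end{proof}

We turn to a single amplifier. Put $f_j=K_j^{120}Q^*$ for $j\ge2$, and $f_1=K_1^{29}Q^*$. Where $c\le y_1,y_2\le CK$, we have
\begin{equation}\label{force}
|U[\bar\omega-\bar m]|\le Cf\,|y|_\tau^{-4}.
\end{equation}
For $j\ge2$ this restates the bound $CQ|x|^{-4}$. For $j=1$, all other pieces lie in $\{|x|\ge K^{-5}\}$, so the left side is at most $CK^{20}Q$, while $|y|_\tau^4\le K^9$.

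We call a particle \emph{tracked} if its Euler position satisfies $|z(T)|\le4N^2$. By \eqref{zeq}, tracked particles stay in $\{|z|\le4N^2+CN\}$. At each time they fill the square $\{|z|\le3N^2\}$, which contains the support of $W$. For a tracked particle and a good path, let $z^\nu(t)$ be the position under $X^\nu$, and let $\xi=z^\nu-z$. The noise in $z^\nu$ is
\begin{equation*}
Z(t)=\sqrt{2\nu}\,K^{31}\Big(\int_0^te^{-\tau}dB^1,\ \int_0^te^{\tau}dB^2\Big).
\end{equation*}
Integration by parts gives $|Z|\le Z^*:=L^3\sqrt\nu\,K^{32}N$ for good paths. It also shows that $Z_1$ varies by at most $Z^*/K$ on an interval where $\theta_j\ge0$, and that the same holds for $Z_2$ where $\theta_j\le0$. By \eqref{match},
\begin{equation}\label{noise}
Z^*=L^3\delta N^{1/2}\quad\text{if }j=1,\qquad Z^*\le f/K\quad\text{if }j\ge2.
\end{equation}
Let $d(t)=Z^*+\sup|\xi-Z|$, where the supremum is over tracked particles, good paths, and times up to $t$. Then $d$ is continuous and $|\xi|\le d$. Lastly, put
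\begin{equation*}
I_i=\Gamma^{-1}\int\bar W\cos z_i\,dy,\qquad\gamma=NK^{-2}\Gamma=K^{-9}N^5.
\end{equation*}
Note that $|I_i|\le Cd$ by \eqref{FK}, and that $S_j=K^{-120}\gamma N^{-1/2}$.

\begin{lemma}\label{response}
At all times,
\begin{equation}\label{crude}
K^{120}(|q|+h)\le C(K^{-3/2}+K^{-1}f).
\end{equation}
As long as $f\le K^{-5/4}$ and $d\le N$, we also have $K^{120}h\le K^{-7}(f+\Gamma d)$ and
\begin{align}
\frac d{dt}(\xi-Z)&=N\big(b_2(\sin z_2^\nu-\sin z_2),\ b_1(\sin z_1^\nu-\sin z_1)\big)\label{xieq}\\
&\qquad+w+O(N^{-3}d+K^{-1/2}f),\notag\\
K^{120}q'&=\gamma\big(b_2'I_2-b_1'I_1+O(N^{-3}d)\big)+O(K^{-1}f).\label{qeq}
\end{align}
Here $w_i=Ky_iU_i[\bar\omega-\bar m]$ is evaluated at $z^\nu$, and $|w|\le CKe^{-4|\tau|}f$.
\end{lemma}
\begin{proof}
Neither diffusion nor the strain $\tau'(x_1,-x_2)$ changes $\int x_1x_2m$. Moreover, applying $y_1\partial_1-y_2\partial_2$ to $G_\tau$ in each of its two variables and adding the results gives $\partial_\tau G_\tau$. Therefore
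\begin{equation}\label{qid}
\begin{split}
K^{120}q'&=\frac12\iint\partial_\tau G_\tau\,(m_\nu\otimes m_\nu-m\otimes m)\,dy\,dy'+\int y_1y_2(R_1+R_2)\,\bar m\,dy\\
&\qquad+\int y_1y_2(U_1+U_2)[\bar\omega-\bar m]\,m_\nu\,dy.
\end{split}
\end{equation}
The kernel $\partial_\tau G_\tau$ is bounded, being a sum of four terms of the form $\pm\frac1{2\pi}\partial_\tau\log|\cdot|_\tau$. So the first term is $O(N^{12}K^{-2})$. By \eqref{ext}, the second is $O(K^{120}h)$, and $K^{120}h\le CK^{-7}N^6$ by Lemma \ref{rough}(iii). By \eqref{force} and $|y|_\tau^2\ge2y_1y_2$, the third is at most $Cf(N^6K^{-2}+\Gamma)\le K^{-1}f$. This proves \eqref{crude}.

Now let $f\le K^{-5/4}$ and $d\le N$, so that $W_\nu$ lies in $\Sigma_0$. Suppose also that, for good paths, the particles of $\sigma^i$ have so far remained in $\Sigma_i$. By Lemma \ref{shear}(i),(ii), \eqref{FK}, and \eqref{force}, the difference of the two velocities on $\Sigma_1\cup\Sigma_2$ is bounded in natural coordinates by
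\begin{equation*}
CLN^5\|\bar\sigma\|_{L^\infty}+CK^{-1}(f+N^6\Gamma d).
\end{equation*}
This bound, the Euler velocity, and the noise all tend to $0$ as $L\to\infty$, so the supposition persists. We apply the maximum principle to
\begin{equation*}
(\partial_t+v_\nu\cdot\nabla-\nu\Delta)\bar\sigma=-\bar v\cdot\nabla\sigma+\nu\Delta\sigma.
\end{equation*}
Since $\|\sigma^i\|_{C^2}\le CN/K$, the last term is negligible, and Gronwall's Lemma gives $\|\bar\sigma\|_{L^\infty}\le CN^7K^{-2}(f+\Gamma d)$. Hence
\begin{equation}\label{sigmabar}
\|\bar\sigma\|_{L^1(dy)}\le CN^{12}K^{-2}(f+\Gamma d).
\end{equation}
The bound on $h$ follows, because $K^{127}h\le CK\|\bar\sigma\|_{L^1}+C\Gamma d/K$.

To prove \eqref{xieq}, we split the drift of $\xi$ into four parts. The field of $\omega-W$, evaluated at $z^\nu$ and at $z$, gives the first term of \eqref{xieq} up to $O(N^{-4}d)$, by \eqref{stream} and \eqref{ext}. The field of $\bar\omega-\bar m$ gives $w$, which is bounded by \eqref{force}. The field of $\bar\sigma$ is $O(N^{18}K^{-1}(f+\Gamma d))$, by \eqref{sigmabar} and Lemma \ref{shear}(i). Finally, Lemma \ref{kernel}, applied in the variable $x$, shows that the field of $W_\nu$ at $z^\nu$ and the field of $W$ at $z$ differ, in the coordinates $z$, by at most
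\begin{equation}\label{WW}
CLe^{2|\tau|}K^{-5}d\le K^{-2}d.
\end{equation}

To prove \eqref{qeq}, we expand the first term of \eqref{qid}. The terms containing $\bar\sigma$ are $O(N^6K^{-1}\|\bar\sigma\|_{L^1})$. The self-interaction of $W$ is $\int(y_2\dot y_1+y_1\dot y_2)W\,dy$, where $\dot y$ is the field of $W$. By \eqref{FK} and \eqref{WW}, it differs from that of $W_\nu$ by $O(K^{-3}\Gamma d)$. These terms fit into the errors in \eqref{qeq}. What remains is $\int\partial_\tau\psi[\sigma]\,\bar W\,dy$, which equals $\gamma(b_2'I_2-b_1'I_1+O(N^{-5}d))$ by \eqref{stream}.
\end{proof}

We can now show that each amplifier emits a pulse of size $S_j$ at time $t_{j+1}$.

\begin{prop}\label{stage}
For each $j\le J$ there is a positive number $A_j\approx S_j$ such that, on $[0,T]$,
\begin{equation*}
|q_j-A_j\beta_j|+h_j\le CA_j/L+CK_j^{-1/4}Q^*.
\end{equation*}
\end{prop}
\begin{proof}
We assume the statement for all indices less than $j$. We omit the index $j$, and we translate time so that $t_j=0$.

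\emph{Step 1: upper bounds for $t\le n$.} We work for as long as $Q^*\le NS_j$ and $d_i\le N_i$ for all $i\ge j$. These conditions hold initially, and under them all of Lemma \ref{response} applies to each $i\ge j$. For $i>j$ we have $0\le\theta_i\le\frac12$, so both shears are negligible. Then \eqref{xieq}, \eqref{noise}, and \eqref{qeq} give
\begin{equation}\label{idle}
d_i\le CK_if_i\le1,\qquad|q_i|+h_i\le CK_i^{-1}Q^*\qquad(i>j).
\end{equation}
For $i=j$, Lemma \ref{response} gives
\begin{equation}\label{own}
|q|+h\le CK^{-120}\gamma d+CK^{-1}Q^*.
\end{equation}
We combine these bounds with the inductive hypothesis and Lemma \ref{gen}, absorb the small multiples of $Q^*$, and apply Gronwall's Lemma. In view of \eqref{match}, the result is
\begin{equation}\label{Qbound}
Q^*\le L^CS_{j-1}+CK^{-120}\gamma d,\qquad Kf\le L^C\delta+K^{-7}d.
\end{equation}
When $j=1$, the definition of $f_1$ allows us to replace $L^C\delta$ by $\delta/K$.

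On a time interval where $\theta\ge0$, let $[\,\cdot\,]$ denote the increment. By \eqref{xieq},
\begin{equation}\label{step}
\begin{split}
[\xi_1]&=O(L^C\delta+N^{-3}d),\\
[\xi_2]&=N\int b_1(\sin z_1^\nu-\sin z_1)\,dt+[Z_2]+O(L^C\delta+N^{-3}d).
\end{split}
\end{equation}
Where $\theta\le0$, the same holds with the indices exchanged. For $t\le\frac12$, property ($\theta1$) gives $e^{-4|\tau|}\le CN^{-1/2}$, and so $|\xi_1|\le L^C\delta N^{-1/2}+CN^{-3}d$. Since $b_1$ is negligible on $[\frac12,1]$, we obtain $d(1)\lesssim\delta N^{1/2}$. Applying \eqref{step} on successive unit intervals yields
\begin{equation}\label{upper}
d(k)\lesssim\delta N^{k-1/2}\quad(1\le k\le n),\qquad\text{so that}\quad d(n)\lesssim N^{-1/4}.
\end{equation}
By \eqref{Qbound}, $Q^*\lesssim N^{1/4}S_j$. Our working assumptions therefore persist up to time $n$.

\emph{Step 2: the input.} We call a tracked particle \emph{regular} if $|\sin2z_i(k)|\ge1/L$ for $i=1,2$ and $k=0,\dots,n$. The Euler flow preserves area, so the other tracked particles occupy $z$-area at most $CN^4/L$. We claim that, for all regular particles and for a set of good paths of probability at least $\frac12$,
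\begin{equation}\label{seed}
|\xi_2(1)|\gtrsim\delta N^{1/2}.
\end{equation}

Suppose that $j=1$. By \eqref{xieq} and the improved form of \eqref{Qbound}, $|\xi_1|\lesssim\delta/N$ on $[0,1]$. Hence $\xi_2(1)=Z_2(1)+O(L^C\delta)$. The variable $Z_2(1)$ is Gaussian with variance $2\nu K^{62}\int_0^1e^{2\tau}dt\ge c\delta^2N/L$, and \eqref{seed} follows.

Suppose that $j\ge2$, and let $t\le\frac12$. By \eqref{upper} and \eqref{match}, $K^{-120}\gamma d\le K^{-1}S_{j-1}$, so $Q^*\lesssim S_{j-1}$. The inductive hypothesis, \eqref{idle}, and \eqref{own} now show that
\begin{equation*}
q_{j-1}=A_{j-1}\big(\beta_{j-1}+O(1/L)\big),
\end{equation*}
and that every term of $Q$ other than $g$ and $|q_{j-1}|$ is $O(A_{j-1}/L)$. By Lemma \ref{gen} and \eqref{pulse}, $g=O(A_{j-1}/L)$ as well. On $\Sigma_0$ we have $x_2^2/x_1^2\le CN^{-1/2}$, so \eqref{far} gives
\begin{equation*}
w_1=\frac4\pi K^{121}A_{j-1}\,e^{-4\tau}\big(\beta_{j-1}+O(1/L)\big).
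\end{equation*}
By ($\theta1$) and \eqref{pulse},
\begin{equation*}
\int_{|t|\le1/L}e^{-4\tau}\beta_{j-1}\,dt\ge cN^{-1/2}L^{-1},\qquad\frac1L\int_{t\le1/2}e^{-4\tau}\,dt\le CN^{-1/2}L^{-3/2}.
\end{equation*}
Here $\beta_{j-1}\ge0$ and $K^{121}A_{j-1}\approx\delta$, while the remaining terms in \eqref{xieq} contribute $O(\delta N^{-2})$ to $\xi_1$. It follows that $\xi_1\gtrsim\delta N^{-1/2}$ throughout $[\frac18,\frac12]$. For a regular particle, \eqref{zeq} and \eqref{upper} show that on this interval
\begin{equation}\label{linear}
\sin z_1^\nu-\sin z_1=\big(\cos z_1(0)+O(N^{-1/5})\big)\xi_1,\qquad|\cos z_1(0)|\ge\frac1{2L}.
\end{equation}
The integral of $b_1$ over $[\frac18,\frac12]$ is at least $c/L$, and $b_1$ is negligible at all other times $t\le1$. Thus \eqref{step} gives \eqref{seed} for every good path.

\emph{Step 3: amplification.} Take a particle and a path as in \eqref{seed}. Let $2\le k\le n$, and let $i=2$ if $k$ is even and $i=1$ if $k$ is odd. Suppose that $|\xi_i(k-1)|\gtrsim\delta N^{k-3/2}$. By \eqref{step} and \eqref{upper}, the relative change of $\xi_i$ on $[k-1,k]$ is at most $N^{-1/3}$, and by \eqref{zeq}, $z_i$ changes by $O(N^{-4})$. Using the analogue of \eqref{linear} in \eqref{step}, we see that the other component of $\xi(k)$ has size $\gtrsim\delta N^{k-1/2}$. Since $n$ is even, induction on $k$ gives
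\begin{equation}\label{lower}
|\xi_1(n)|\approx N^{-1/4}.
\end{equation}

\emph{Step 4: the sign of $I_1(n)$.} After time $n$ we have $\theta\ge0$. By \eqref{zeq}, from then until the final time $z_1$ changes by $O(N^{-4})$ and $z_2$ by $O(N)$. Hence $W(n)=K^{-5}(\chi\phi+O(1/N))$, where $\phi(z)=\cos z_1$. Let $\Phi$ be the map $X^\nu\circ X^{-1}$ at time $n$, written in the coordinates $z$. It preserves area, so
\begin{equation*}
\int\chi\phi\,(\phi\circ\Phi-\phi)\,dz=-\frac12\int\chi\,(\phi\circ\Phi-\phi)^2dz+\frac12\int(\chi-\chi\circ\Phi)(\phi\circ\Phi)^2dz.
\end{equation*}
For good paths, the homeomorphism $\Phi$ moves the points of $\{|z|\le3N^2\}$ by at most $d(n)$. The image of this square therefore covers the support of $\chi$. So $\chi\circ\Phi$ is supported in the square, and the last integral is $O(N^2d(n))$. By \eqref{FK},
\begin{equation*}
P:=-I_1(n)=\frac1{2N^4}\,\E\Big[1_{\rm good}\int\chi\,(\phi\circ\Phi-\phi)^2dz\Big]+O(d(n)/N).
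\end{equation*}
Regular particles fill most of $\{|z|\le N^2\}$ and satisfy $|\sin z_1(n)|\ge1/(2L)$. Therefore \eqref{upper} and \eqref{lower} show that $P>0$ and $P\approx N^{-1/2}$.

\emph{Step 5: the output.} For $t\le n-1$ we have $d\lesssim N^{-5/4}$. On $[n-1,n]$, the coefficient $b_1'$ is negligible and $|\xi_2|\lesssim N^{-5/4}$. Thus $|b_1'I_1|+|b_2'I_2|\lesssim N^{-5/4}$ for all $t\le n$.

Now let $t\ge n$ and $f(t)\le K^{-5/4}$. As long as $d\le N$, \eqref{xieq} shows that $\xi_1$ has changed by $O(K^{-1/4}+N^{-3}d)=O(N^{-2})$ since time $n$. It then gives $d\lesssim N^{3/4}$, so the condition $d\le N$ persists. Since $z_1$ changes by $O(N^{-4})$, we get $I_1(t)=-P+O(N^{-2})$. Consequently, at every time at which $f\le K^{-5/4}$, \eqref{qeq} becomes
\begin{equation*}
K^{120}q'=\gamma\big(Pb_1'1_{\{t\ge n\}}+O(1/N)\big)+O(K^{-1}f).
\end{equation*}
Set $A_j=K^{-120}\gamma P/L_j$, so that $A_j\approx S_j$. We integrate using \eqref{pulse}, and we recall the bound on $h$ in Lemma \ref{response} and that $f\le K^{120}Q^*$. This proves the proposition at these times. If instead $f>K^{-5/4}$, then both $K^{120}A_j$ and the right side of \eqref{crude} are at most $CK^{-1/4}f$, and the proposition again holds.
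\end{proof}

We return to the original time variable. Proposition \ref{stage}, Lemma \ref{gen}, and Gronwall's Lemma give $Q^*(T)\le CA_J$. Since $T=t_{J+1}$, \eqref{pulse} and Proposition \ref{stage} then give $q_J(T)\ge cA_J$. Let $\phi$ be the product of $x_1x_2$ with a radial cutoff which equals $1$ on $\cA_J$, vanishes on the other annuli and outside $B(0,1)$, and has bounded derivative in $\log|x|$. Then $|\nabla\phi|\le C$, and up to a negligible term,
\begin{equation*}
4q_J(T)=\int_{\R^2}\phi\,\bar\omega(T)\,dx=-\int_{\R^2}\nabla^\perp\phi\cdot\bar v(T)\,dx.
\end{equation*}
Since $A_J\approx K_J^{-129}N_J^{9/2}$, we conclude that for large $L$,
\begin{equation*}
\|\bar v(T)\|_{L^1(B(0,1))}\ge K_J^{-129}=\big(K_1^{-129/\lambda}\big)^{\lambda^J}\ge\nu^{\lambda^J}.
\end{equation*}
By Lemma \ref{rough}(iii), $\omega^0$ is supported in $\{|x|\le K_J^{-1/5}\}$. This proves Lemma \ref{key}. \qed

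\end{document}
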